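\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,url}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}

\title{Wigner Crystallization for One-Dimensional Fermions with Long-Range Repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ground state of spinless fermions on the line with repulsion $|x|^{-s}$, $0<s<1$, is a crystal at every positive coupling. In a harmonic trap scaled to keep the density of order one, each particle in the bulk has bounded position variance, and every local limit is periodic and not translation invariant. For the Coulomb repulsion $s=1$, the largest variance in the bulk is of order $\sqrt{\log N}$. The proofs rest on a quantum version of the monotonicity of Hermite roots behind Shlyakhtenko's free isoperimetric inequality.
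\end{abstract}

\section{Introduction.}
Wigner \cite{Wig34} predicted that repulsion alone can arrange a gas of electrons into a lattice. In one dimension the problem can be posed as follows. Fix $0<s<1$ and $\gamma>0$, and consider the operator
\begin{equation}\label{eq:H}
H_N=-\frac12\Delta+\frac{\omega_N^2}{2}\sum_{j=1}^N x_j^2+\sum_{i<j}\frac{\gamma}{|x_i-x_j|^{s}},\qquad \omega_N^2=\gamma N^{-1-s},
\end{equation}
on antisymmetric functions in $L^2(\R^N)$. The trap takes the place of a neutralizing background. It is tuned so that the particles fill an interval of length of order $N$. Their spacings are then of order one, while the trap frequency tends to zero. The ground state $\psi$ is unique, and $|\psi|^2$ defines the law of the ordered positions $x_1<\dots<x_N$. The question is whether zero-point motion leaves each particle near a fixed site as $N\to\infty$.

Bosonization predicts the answer. For short-range forces the variance of a displacement should diverge like a logarithm \cite{Hal81}. For the Coulomb repulsion $1/|x|$, Schulz \cite{Sch93} found the square root of a logarithm. For slower decay a true crystal is expected (see e.g.\ \cite{DD20}).

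Rigorous results in the presence of thermal or quantum fluctuations have concerned potentials that grow at infinity; see \cite{BlLe15} for a survey. For the potential $-|x|$, which reduces to ordered harmonic oscillators, classical crystallization is due to Kunz \cite{Kun74}, Brascamp and Lieb \cite{BL75}, and Aizenman and Martin \cite{AM80}. The quantum case was proved at low density in \cite{BL75} and at all densities by Jansen and Jung \cite{JJ14}. Pei \cite{Pei26} recently obtained bounded displacements for the classical gas with potential $-|x|^a$, $0<a<1$. For the potential in \eqref{eq:H}, the classical gas on a circle has unbounded fluctuations at every positive temperature \cite{Bou22}. To our knowledge, crystallization of a quantum ground state on the line has not been proved for any pair potential that vanishes at infinity.

We prove the prediction for \eqref{eq:H} at every coupling.

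\begin{theorem}\label{thrm:crystal}
Let $0<s<1$, $\gamma>0$ and $z\in(-R,R)$. Put $\ell=1/\rho(z)$ and $\Gamma=\gamma\ell^{2-s}$. The point processes $\sum_j\delta_{x_j-Nz}$ are tight, and each subsequential limit in law has the form
\begin{equation}\label{eq:limit}
\Xi=\sum_{m\in\Z}\delta_{\theta+m\ell+\xi_m},
\end{equation}
where $\theta$ is not random and $(\xi_m)$ is a stationary centered sequence with $\E\xi_0^2\leq C_s\ell^2/\sqrt\Gamma$. The law of $\Xi$ is invariant under translation by $\ell$, and is singular with respect to its translate by any $t\notin\ell\Z$. If $\Gamma$ exceeds a constant depending only on $s$, then the mean density of $\Xi$ is itself nonconstant.
\end{theorem}

Here $C_s$ depends only on $s$, and $\rho$ is the macroscopic density
$$\rho(y)=A_s(R^2-y^2)_+^{(1+s)/2},\qquad A_s=\frac{\cos(\pi s/2)}{\pi s(1+s)},$$
with $R$ chosen so that $\int\rho=1$. We write $\alpha:[0,1]\to[-R,R]$ for its quantile map. The number $\Gamma$ compares potential and kinetic energy at the scale of one spacing. It takes every positive value as $\gamma$ varies.

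Subsequences are unavoidable. At $z=0$ the proof gives $\theta=0$ for odd $N$ and $\theta=-\ell/2$ for even $N$, so the center of the trap detects the parity of $N$.

Theorem~\ref{thrm:crystal} will be deduced from the following estimate on individual particles, which we establish first.

\begin{theorem}\label{thrm:variance}
Let $0<s<1$, $\gamma>0$, and let $j=j_N$ satisfy $j/N\to u\in(0,1)$. Put $\ell=\alpha'(u)$ and $\Gamma=\gamma\ell^{2-s}$. Then $\E(x_{j+1}-x_j)\to\ell$, and for each integer $L\geq1$,
\begin{equation}\label{eq:variance}
\limsup_{N\to\infty}\Var\left(\frac{x_j+\dots+x_{j+L-1}}{L}\right)\leq \frac{C_s\ell^2}{\sqrt\Gamma}\,L^{-(1-s)/2}.
\end{equation}
\end{theorem}

The case $L=1$ says that $\Var x_j$ stays bounded, however weak the repulsion. Free fermions in a trap are distributed as GUE eigenvalues, and at unit density their variance is of order $\log N$ (cf.\ \cite{Gus05}).

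One may ask what happens at $s=1$. We show that boundedness fails there, and that the largest variance in the bulk is of exact order $\sqrt{\log N}$, as Schulz's calculation suggests (Theorem~\ref{thrm:Coulomb}). We do not prove that the law of $(\xi_m)$ in Theorem~\ref{thrm:crystal} is the same for all subsequences, nor that the mean density is nonconstant for small $\Gamma$.

Our starting point is Shlyakhtenko's proof of the free Bobkov inequality \cite[Lemmas 1 and 6(f)]{Shl26}. He compares the roots of the Hermite polynomials of degrees $n$ and $n-1$ without rescaling, shows that the displacement of the $i$-th root is monotone in $i$, and iterates. Lemma~\ref{lem:monotone} below is the same statement for quantum ground states, in the sense of a coupling. Particles can be removed from either end, so a single gap is squeezed between averages of macroscopically many gaps of slightly smaller and slightly larger systems. This gives the lattice constant at every bulk index, the periodicity of the limit, and the lower bounds on spring constants needed to compare the gas with a harmonic crystal.

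\subsection{Acknowledgments}
Several other ideas are borrowed. Monotonicity of gaps under a stochastic dynamics was found by Tsai \cite{Tsa16} for Dyson Brownian motion, and Aggarwal and Huang \cite{AH23} have a version for non-intersecting Brownian bridges. Log-concavity of path integrals was applied to crystallization in \cite{BL75}. The use of deterministic flows to bound an inverse random Hessian follows Pei \cite{Pei26}. The passage from bounded fluctuations to singular translates goes back to \cite{AM80,AGL01}. The lower bound in Theorem~\ref{thrm:Coulomb} uses the third-moment sum rule, as in \cite{MP68}.

\section{Proof of Theorem~\ref{thrm:variance}.}
We will vary the number of particles while keeping the trap fixed. Let $0<s\leq1$ and $\omega>0$, and put $w(r)=\gamma r^{-s}$. On the chamber $W_n=\{x_1<\dots<x_n\}$ define
$$U_n(x)=\frac{\omega^2}{2}|x|^2+\sum_{i<j}w(x_j-x_i),$$
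and set $U_n=+\infty$ elsewhere. Restriction to $W_n$ identifies the $n$-fermion Hamiltonian with $H=-\frac12\Delta+U_n$ with Dirichlet boundary conditions. This operator has a trace class semigroup and a unique positive normalized ground state $\psi$. Let $P_n=\psi^2dx$, with expectation $\E_n$, and write $g_k=x_{k+1}-x_k$ for the gaps.

We use the following standard facts \cite{Bor74,BL76}. Log-concavity of probability measures is preserved by linear maps and weak limits, and weak convergence of log-concave laws implies convergence of all moments. If $Y$ is a log-concave real random variable, then, with absolute constants,
\begin{gather}
\E|Y|^p\leq C(\E|Y|)^p\qquad(1\leq p\leq3),\label{eq:moments}\\
\mathbb P\big(|Y-\E Y|>t\sqrt{\Var Y}\big)\leq Ce^{-ct}.\label{eq:tails}
\end{gather}
Finally, let $S$ be a smooth uniformly convex function on an open convex set. The Brascamp--Lieb inequality \cite{BL76} states that, under the law proportional to $e^{-S}$,
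\begin{equation}\label{eq:BL}
\Var(a\cdot x)\leq\E\big[a\cdot(\nabla^2S)^{-1}a\big].
\end{equation}

For $T>0$ and an integer $M\geq3$, put $\tau=T/M$. For a loop $\mathbf x=(x^t)_{t\in\Z/M\Z}$ in $W_n$, let
$$S_n(\mathbf x)=\sum_t\left(\frac{|x^{t+1}-x^t|^2}{2\tau}+\tau U_n(x^t)\right),$$
and let $Q_n$ be the probability measure proportional to $e^{-S_n}$. Since $w$ is convex, $\nabla^2S_n\geq\tau\omega^2$.

\begin{lemma}\label{lem:loops}
The law of $x^0$ under $Q_n$ converges weakly to $P_n$ as first $M\to\infty$ and then $T\to\infty$. In particular, $P_n$ is log-concave, and all moments converge.
\end{lemma}
\begin{proof}
Up to normalization, the density of $x^0$ at $x$ is
$$\E\exp\Big(-\tau\sum_{t=0}^{M-1} U_n(x+b_{t\tau})\Big),$$
where $b$ is a Brownian bridge from $0$ to $0$ on $[0,T]$. Fix $x\in W_n$. Almost surely the path $x+b$ either stays in $W_n$ or leaves its closure. In the first case the Riemann sums converge to $\int_0^TU_n(x+b_t)dt$. In the second they are infinite for all large $M$.

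The exponential is at most $\exp(-\frac12\omega^2T(|x|-\max|b|)_+^2)$, which is integrable in $(x,b)$. By dominated convergence and the Feynman--Kac formula, the density of $x^0$ tends in $L^1$ to $e^{-TH}(x,x)/\operatorname{Tr}e^{-TH}$. By the eigenfunction expansion, this tends to $\psi^2$ in $L^1$ as $T\to\infty$.
\end{proof}

The next lemma says that removing particles from the ends widens all the remaining gaps.

\begin{lemma}\label{lem:monotone}
Let $n<n'$ and $0\leq b\leq n'-n$. There is a coupling of $x\sim P_{n'}$ and $y\sim P_n$ in which the displacements $d_i=y_i-x_{i+b}$ satisfy
$$d_1\leq d_2\leq\dots\leq d_n.$$
In particular, $\E_{n'}g_{k+b}\leq\E_ng_k$ for $1\leq k<n$.
\end{lemma}
\begin{proof}
The laws $P_n$ are invariant under reflection of the line, and couplings can be composed. It is therefore enough to treat $n'=n+1$ and $b=0$. The existence of such a coupling passes to weak limits. By Lemma~\ref{lem:loops}, it suffices to couple $Q_{n+1}$ and $Q_n$.

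For $S=S_n$ or $S_{n+1}$, consider the diffusion
$$d\mathbf x=-\nabla S(\mathbf x)\,d\sigma+\sqrt2\,dB$$
in an auxiliary time $\sigma$. We check that it does not explode. Let $g$ be the smallest gap in $\mathbf x$. Differentiating $S$ in the direction $(1,2,3,\dots)$ within the slice containing that gap gives $|\nabla S|\geq cg^{-1-s}-C|\mathbf x|$. Also $\Delta S\leq C(1+g^{-2-s})$ and $|\mathbf x|^2\leq CS$. Here the constants may depend on all the parameters. As $2+2s>2+s$, we get
$$\Delta S-|\nabla S|^2\leq C(1+S).$$
The sublevel sets of $S$ are compact in the open domain, so $S$ is a Lyapunov function and there is no explosion. Hence the measure $e^{-S}$ is invariant. By uniform convexity, two solutions with the same noise approach each other exponentially fast. Every solution therefore converges in law to equilibrium.

Start $\mathbf x$ from $Q_{n+1}$, and start $\mathbf y$ from the first $n$ coordinates of each slice of $\mathbf x$. Drive $x_i^t$ and $y_i^t$ by the same Brownian motion for $i\leq n$. Let $F=-w'$, a decreasing convex function. The drift of the $k$-th gap of $y^t$ is the following function of the gaps of $\mathbf y$:
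\begin{align*}
\beta_k^t(g)={}&\frac{g_k^{t+1}-2g_k^t+g_k^{t-1}}{\tau}-\tau\omega^2g_k^t+2\tau F(g_k^t)\\
&+\tau\sum_{\substack{1\leq j\leq n\\ j\neq k,k+1}}\big[F(D_{kj}^t+g_k^t)-F(D_{kj}^t)\big].
\end{align*}
Here $D_{kj}^t$ is the distance from particle $j$ to the nearer end of the $k$-th gap, which is a sum of other gaps. Since $F$ is convex, each bracket is nondecreasing in $D^t_{kj}$. Thus the Jacobian of $\beta$ has nonnegative off-diagonal entries on the positive orthant.

The first $n-1$ gaps in the slices of $\mathbf x$ have the same drift, plus one more bracket coming from $j=n+1$.That bracket is negative, since $F$ is decreasing. Let
$$h_k^t=(y_{k+1}^t-y_k^t)-(x_{k+1}^t-x_k^t),\qquad 1\leq k<n.$$
The noise cancels, and we obtain
$$\frac{dh}{d\sigma}=A(\sigma)h+e(\sigma),\qquad h(0)=0,$$
where $e\geq0$ and $A$ is the average of the Jacobian of $\beta$ along the segment between the two gap vectors. The matrix $A$ is continuous in $\sigma$ and nonnegative off the diagonal, so its propagator has nonnegative entries. Hence $h\geq0$ at all times. Any weak limit of the joint law as $\sigma\to\infty$ is the required coupling.
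\end{proof}

In the next two lemmas we take $s<1$ and $\omega=\omega_N$, while $n$ may differ from $N$. For $c>0$ let
$$\rho_c(y)=A_s(R_c^2-y^2)_+^{(1+s)/2},\qquad R_c=c^{1/(2+s)}R.$$
The measure $\nu_c=\rho_c\,dy$ has mass $c$, and its quantile map is
\begin{equation}\label{eq:alphac}
\alpha_c(u)=c^{1/(2+s)}\alpha(u/c),\qquad0\leq u\leq c.
\end{equation}

\begin{lemma}\label{lem:macro}
If $n/N\to c>0$ and $k/N\to u\in(0,c)$, then $\E_nx_k/N\to\alpha_c(u)$.
\end{lemma}
\begin{proof}
This is the usual mean-field argument. Let
$$\mathcal E(\nu)=\frac12\int y^2d\nu(y)+\frac12\iint|y-y'|^{-s}d\nu(y)d\nu(y').$$
A classical formula (see \cite{BIK15}) gives
$$\int|y-y'|^{-s}\rho_c(y')dy'=\frac{R_c^2}{2s}-\frac{y^2}{2},\qquad|y|\leq R_c.$$
The left side is $C^1$ on $\R$ and convex on each side of $[-R_c,R_c]$, so it dominates the right side everywhere. Since the kernel is strictly positive definite, $\nu_c$ is the unique minimizer of $\mathcal E$ among measures of mass $c$.

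Put $z_i=N\alpha_{n/N}((i-\frac12)/N)$ for $1\leq i\leq n$. The densities $\rho_{n/N}$ are uniformly bounded, so $z_j-z_i\geq b(j-i)$ for $i<j$, with $b>0$ independent of $N$. Dominated convergence gives $U_n(z)/(\gamma N^{2-s})\to\mathcal E(\nu_c)$.

Fix $\eta<1/2$. As a trial state, take a product of translates of one smooth bump of radius $\eta b$, centered at the $z_i$. Its kinetic energy is $O(N)$, and on its support $U_n\leq((1-2\eta)^{-s}+o(1))U_n(z)$. Since $\eta$ is arbitrary, the ground state energy is at most $\gamma N^{2-s}(\mathcal E(\nu_c)+o(1))$. So is $\E_nU_n$.

Now let $\mu_N=N^{-1}\sum_{i\leq n}\delta_{x_i/N}$. The energy bound shows that $\E_n\int y^2d\mu_N$ is bounded, so the laws of $\mu_N$ are tight. Let $\mu$ be a subsequential limit in law. If we truncate the kernel at height $h$, the diagonal contributes only $O(h/N)$ to $\mathcal E(\mu_N)$. Fatou's lemma, followed by $h\to\infty$, gives $\E\,\mathcal E(\mu)\leq\mathcal E(\nu_c)$. Hence $\mu=\nu_c$ almost surely.

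It follows that $x_k/N\to\alpha_c(u)$ in probability. These variables are bounded in $L^2$, because $\min(k,n-k+1)\,x_k^2\leq|x|^2$. Thus their means converge.
\end{proof}

Lemma~\ref{lem:macro} locates a particle only to within $o(N)$. Monotonicity lets us differentiate it at a single index.

\begin{lemma}\label{lem:meanGap}
If $n/N\to1$ and $k/N\to u\in(0,1)$, then $\E_ng_k\to\alpha'(u)$.
\end{lemma}
\begin{proof}
Fix $0<\varepsilon<\min(u,1-u)$ and let $m=\lfloor\varepsilon N\rfloor$. By Lemma~\ref{lem:monotone}, for large $N$ and all $0\leq b,b'\leq m$,
$$\E_{n+m}\,g_{k+b}\leq\E_ng_k\leq\E_{n-m}\,g_{k-b'}.$$
Average over $0\leq b<m$ and $0<b'\leq m$. The sums telescope:
$$\frac1m\E_{n+m}(x_{k+m}-x_k)\leq\E_ng_k\leq\frac1m\E_{n-m}(x_k-x_{k-m}).$$
By Lemma~\ref{lem:macro}, the two outer terms converge to
$$\frac{\alpha_{1+\varepsilon}(u+\varepsilon)-\alpha_{1+\varepsilon}(u)}{\varepsilon}\quad\text{and}\quad\frac{\alpha_{1-\varepsilon}(u)-\alpha_{1-\varepsilon}(u-\varepsilon)}{\varepsilon}.$$
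By \eqref{eq:alphac}, both tend to $\alpha'(u)$ as $\varepsilon\to0$.
\end{proof}

Since the sequence $k$ was arbitrary, $\E_Ng_k-\alpha'(k/N)\to0$ uniformly for $k/N$ in compact subsets of $(0,1)$.

We now return to general $0<s\leq1$ and $\omega>0$, and compare $P_n$ with a harmonic crystal. Define a symmetric matrix $K$ by
$$v\cdot Kv=\omega^2|v|^2+\sum_{i<j}\frac{\gamma s(s+1)}{\E_n[(x_j-x_i)^{2+s}]}\,(v_i-v_j)^2.$$

\begin{lemma}\label{lem:harmonic}
Under $P_n$, we have $\Var(a\cdot x)\leq\frac12\,a\cdot K^{-1/2}a$ for all $a\in\R^n$.
\end{lemma}
\begin{proof}
The Hessian of $S_n$ at $\mathbf x$ is the quadratic form
$$\sum_t\Big(\frac{|v^{t+1}-v^t|^2}{\tau}+\tau\omega^2|v^t|^2+\tau\sum_{i<j}w''(x_j^t-x_i^t)(v_i^t-v_j^t)^2\Big).$$
Write it as $\sum_ec_e(\mathbf x)(b_e\cdot\mathbf v)^2$, with positive coefficients $c_e$ and fixed spanning vectors $b_e$. Thomson's principle says that
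$$\mathbf a\cdot(\nabla^2S_n)^{-1}\mathbf a=\min\Big\{\sum_e\frac{f_e^2}{c_e}:\ \sum_ef_eb_e=\mathbf a\Big\}.$$
The expectation of the minimum is at most the minimum of the expectation over nonrandom $(f_e)$. Thus $\E(\nabla^2S_n)^{-1}\leq\mathcal H^{-1}$, where $\mathcal H$ is the form with coefficients $1/\E[1/c_e]$.

All slices have the same law under $Q_n$, so $\mathcal H$ is the form
$$\sum_t\Big(\frac{|v^{t+1}-v^t|^2}{\tau}+\tau\,v^t\cdot K'v^t\Big),$$
where $K'$ is defined like $K$ from the law of $x^0$. Apply \eqref{eq:BL} and take the Fourier transform in $t$:
$$\Var(a\cdot x^0)\leq\frac1T\sum_{-M/2<p\leq M/2}a\cdot\Big(K'+\frac4{\tau^2}\sin^2\frac{\pi p}{M}\Big)^{-1}a.$$
The $p$-th term is at most $|a|^2/(\omega^2+16p^2/T^2)$. Let $M\to\infty$ and then $T\to\infty$. By Lemma~\ref{lem:loops}, $K'\to K$ and the left side tends to the variance under $P_n$. The right side tends to
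$$\frac1{2\pi}\int_\R a\cdot(K+q^2)^{-1}a\,dq=\frac12\,a\cdot K^{-1/2}a,$$
as required.
\end{proof}

Write $\hat a(q)=\sum_ja_je^{\mathrm iqj}$. For $t>0$ put $\lambda(t)=t^{1+s}$ if $s<1$, and $\lambda(t)=t^2\log(1+\frac1{2t})$ if $s=1$.

\begin{lemma}\label{lem:Fourier}
Let $I$ be a set of $m\geq2$ consecutive indices, and suppose that $\E_ng_k\leq2\ell$ whenever $k,k+1\in I$. Put $\Gamma=\gamma\ell^{2-s}$. Then for $a$ supported in $I$,
$$\Var(a\cdot x)\leq\frac{|\hat a(0)|^2}{m\omega}+\frac{C_s\ell^2}{\sqrt\Gamma}\cdot\frac1m\sum_{p=1}^{m-1}\frac{|\hat a(\pi p/m)|^2}{\sqrt{\lambda(p/m)}}.$$
\end{lemma}
\begin{proof}
Relabel so that $I=\{1,\dots,m\}$. By \eqref{eq:moments}, for $i<j$ in $I$ the coefficient of $(v_i-v_j)^2$ in $K$ is at least $3\kappa|i-j|^{-2-s}$, where $\kappa=c_s\gamma\ell^{-2-s}=c_s\Gamma\ell^{-4}$.

Extend $v|_I$ to a $2m$-periodic sequence $\tilde v$ with $\tilde v_{1-i}=\tilde v_i$, and define
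$$v\cdot\Lambda v=\frac12\sum_{i\in I}\sum_{0<|d|<m}|d|^{-2-s}(\tilde v_i-\tilde v_{i+d})^2.$$
For $i,j\in I$, the only copies of $j$ that can occur as $i+d$ are $j$, $1-j$ and $2m+1-j$. Each is at distance at least $|i-j|$ from $i$. Hence $K\geq\omega^2+\kappa\Lambda$. The square root is operator monotone, so $K^{-1/2}\leq(\omega^2+\kappa\Lambda)^{-1/2}$.

On $\R^I$ the matrix $\Lambda$ has orthonormal eigenvectors $e_p$, $0\leq p<m$, proportional to $\cos(\pi p(i-\frac12)/m)$. They satisfy $(a\cdot e_p)^2\leq\frac2m|\hat a(\pi p/m)|^2$. The eigenvalue of $e_0$ is zero. For $p\geq1$ the eigenvalue is
$$2\sum_{d=1}^{m-1}\frac{1-\cos(\pi pd/m)}{d^{2+s}}\geq\frac{4p^2}{m^2}\sum_{d=1}^{D}d^{-s}\geq\lambda(p/m),$$
where $D=\min(\lfloor m/p\rfloor,m-1)\geq m/(2p)$, and we used $1-\cos\pi t\geq2t^2$ on $[0,1]$. Now apply Lemma~\ref{lem:harmonic}.
\end{proof}

We can now finish the proof of Theorem~\ref{thrm:variance}. Its first assertion is Lemma~\ref{lem:meanGap}. By the uniformity noted after that lemma, there is $\varepsilon>0$ such that Lemma~\ref{lem:Fourier} applies to $I=\{i:|i-j|\leq\varepsilon N\}$ for all large $N$. Let $a$ equal $1/L$ on $\{j,\dots,j+L-1\}$ and vanish elsewhere. Then $|\hat a(\pi t)|\leq\min(1,(Lt)^{-1})$ for $0<t\leq1$. Bounding the sum by an integral gives
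$$\Var(a\cdot x)\leq\frac1{m\omega_N}+\frac{C_s\ell^2}{\sqrt\Gamma}\int_0^\infty\min\big(1,(Lt)^{-2}\big)\,t^{-(1+s)/2}dt.$$
Since $s<1$, the integral is a finite multiple of $L^{-(1-s)/2}$. Also $m\omega_N$ is of order $N^{(1-s)/2}$, which tends to infinity. This proves \eqref{eq:variance}.

\section{Proof of Theorem~\ref{thrm:crystal}.}
Let $u=\alpha^{-1}(z)$, so that $\alpha'(u)=1/\rho(z)=\ell$. By Lemma~\ref{lem:macro}, for large $N$ there is an index $j$ with $\E x_j\leq Nz<\E x_{j+1}$, and $j/N\to u$. By Theorem~\ref{thrm:variance}, for each fixed $m\in\Z$ the variable $x_{j+m}-Nz$ has bounded mean and variance.

Every subsequence therefore has a further subsequence along which $\E x_j-Nz$ converges to a number $\theta$, and $(x_{j+m}-Nz)_m$ converges in finite-dimensional distributions to a nondecreasing sequence $(y_m)_{m\in\Z}$. Write $y_m=\theta+m\ell+\xi_m$. Theorem~\ref{thrm:variance}, uniform integrability and Fatou's lemma give $\E\xi_m=0$ and
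\begin{equation}\label{eq:blocks}
\E\Big(\frac1L\sum_{i=0}^{L-1}\xi_{m+i}\Big)^2\leq\frac{C_s\ell^2}{\sqrt\Gamma}L^{-(1-s)/2},\qquad m\in\Z,\ L\geq1.
\end{equation}
By Chebyshev's inequality and monotonicity, $y_m\to\pm\infty$ almost surely as $m\to\pm\infty$. As the particles are ordered, the point processes converge in law, in the vague topology, to $\Xi=\sum_m\delta_{y_m}$. This proves tightness and gives \eqref{eq:limit}.

To prove stationarity we use Lemma~\ref{lem:monotone} again. Let $g_k'$ be the gaps of $N-1$ particles in the same trap. There is a coupling with $g_k\leq g_k'$ for all $k\leq N-2$, and another with $g_{k+1}\leq g_k'$ for all such $k$. For $k=j+m$, the means of $g_k$, $g_{k+1}$ and $g_k'$ all tend to $\ell$, by Lemma~\ref{lem:meanGap}. So in each coupling the differences tend to zero in $L^1$. Hence $(g_{j+m})_m$ and $(g_{j+m+1})_m$ have the same limit in law, and $(y_{m+1}-y_m)_m$ is stationary. For each $L$, the sequence
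$$\xi_m-\frac1L\sum_{i=0}^{L-1}\xi_{m+i}=\frac1L\sum_{i=0}^{L-1}\big(i\ell-(y_{m+i}-y_m)\big)$$
is then stationary in $m$. Letting $L\to\infty$ and using \eqref{eq:blocks}, we see that $(\xi_m)$ is stationary. Thus the law of $\Xi$ is invariant under translation by $\ell$.

Let $\Omega_\theta$ be the set of configurations whose increasing enumeration $(\zeta_m)_{m\in\Z}$ satisfies
$$\lim_{L\to\infty}\frac1L\sum_{m=0}^{L-1}(\zeta_m-m\ell)\in\theta+\ell\Z.$$
The condition does not depend on which point is labeled $0$. By the ergodic theorem and \eqref{eq:blocks}, $\Xi\in\Omega_\theta$ almost surely. Its translate by $t$ lies in $\Omega_{\theta+t}$, which is disjoint from $\Omega_\theta$ unless $t\in\ell\Z$. This proves singularity.

Finally, by stationarity,
$$\E\int_{[0,\ell)}\cos\frac{2\pi(x-\theta)}{\ell}\,\Xi(dx)=\E\cos\frac{2\pi\xi_0}{\ell}\geq1-\frac{2\pi^2C_s}{\sqrt\Gamma}.$$
For large $\Gamma$ this is positive, so the mean density is not constant. The proof of Theorem~\ref{thrm:crystal} is complete.

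The values of $\theta$ at $z=0$ stated in the introduction follow from the symmetry $\E x_{N+1-j}=-\E x_j$.

\section{An analog of Theorem~\ref{thrm:variance} for the Coulomb repulsion.}
In this section $s=1$. To keep the spacings of order one we take
$$\omega^2=\omega_N^2=\gamma N^{-2}\log N.$$
The macroscopic densities are now $\rho_c(y)=\frac14(R_c^2-y^2)_+$ with $R_c=(3c)^{1/3}$. We define $\nu_c$, $\alpha_c$ and $\alpha=\alpha_1$ from them as before, so \eqref{eq:alphac} still holds. Let $E_N$ be the ground state energy of $N$ particles. We first check that the mean gaps behave as they did for $s<1$.

\begin{lemma}\label{lem:macroCoulomb}
With these definitions, Lemmas~\ref{lem:macro} and~\ref{lem:meanGap} hold for $s=1$. Moreover, $E_N=O(N\log N)$.
\end{lemma}
\begin{proof}
Let $\mathcal E(\nu)=\frac12\int y^2d\nu+\int f^2dy$ if $\nu=f\,dy$, and $\mathcal E(\nu)=\infty$ otherwise. This functional is strictly convex. The function $y^2/2+2\rho_c(y)$ is constant on the support of $\rho_c$ and larger outside it. So $\nu_c$ is the unique minimizer of mass $c$.

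Use the trial state of Lemma~\ref{lem:macro}. The ratio $(j-i)/(z_j-z_i)$ is the mean of $\rho_{n/N}$ over $[z_i/N,z_j/N]$. It is therefore bounded, and it equals $\rho_c(z_i/N)+o(1)$ uniformly for $0<j-i\leq N/\log N$. The other pairs contribute $O(N\log\log N)$ to the energy. It follows that the ground state energy of $n$ particles is at most $\gamma N\log N\,(\mathcal E(\nu_c)+o(1))$.

Conversely, let $J$ be an interval, and suppose that $p=N\mu_N(J)$ particles lie in $NJ$. For $1\leq d<p$, the $p-d$ distances $x_{i+d}-x_i$ among them have sum at most $dN|J|$. By Cauchy--Schwarz, the sum of $1/(x_j-x_i)$ over all pairs of these particles is at least
$$\sum_{d=1}^{p-1}\frac{(p-d)^2}{dN|J|}\geq\frac{p^2(\log p-2)}{N|J|}=N\log N\Big(\frac{\mu_N(J)^2}{|J|}+o(1)\Big),$$
uniformly in the configuration. So any subsequential limit $\mu$ of $\mu_N$ satisfies
$$\E\Big[\frac12\int y^2d\mu+\sum_J\frac{\mu(J)^2}{|J|}\Big]\leq\mathcal E(\nu_c)$$
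for every finite family of disjoint open intervals $J$. Take the intervals from a shifted dyadic grid that avoids the atoms of $\E\mu$, and refine it. Monotone convergence gives $\E\,\mathcal E(\mu)\leq\mathcal E(\nu_c)$, so $\mu=\nu_c$ almost surely. The rest of the proof of Lemma~\ref{lem:macro}, and the proof of Lemma~\ref{lem:meanGap}, are unchanged.
\end{proof}

For a lower bound on fluctuations we use sum rules. Take $n=N$. Let $\phi\in C_c^\infty(\R)$ be real, let $\Phi'=\phi$, and put $G=\sum_i\Phi(x_i)$. Denote by $m_k(\phi)$ the $k$-th moment of the spectral measure of $H-E_N$ in the vector $(G-\E G)\psi$. In particular, $m_0(\phi)=\Var G$.

\begin{lemma}\label{lem:sumRules}
We have $m_1(\phi)=\frac12\E\sum_i\phi(x_i)^2$ and, with an absolute constant $C$,
$$m_3(\phi)\leq C\big(E_N\|\phi'\|_\infty^2+N\|\phi''\|_\infty^2+N\omega^2\|\phi\|_\infty^2\big).$$
\end{lemma}
\begin{proof}
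Let $D=\sum_i(\phi(x_i)\partial_i+\frac12\phi'(x_i))$. The eigenvalue equation gives $(H-E_N)(G\psi)=-D\psi\in L^2$. Pairing with $G\psi$ and integrating by parts gives $m_1$. Also $m_3=\mathfrak q(D\psi)$, where $\mathfrak q$ is the quadratic form of $H-E_N$, taken to be $+\infty$ off its domain.

For small $t$ let $X_t(x)=(x_i+t\phi(x_i))_i$ and $J_i=1+t\phi'(x_i)$. Define a unit vector $\psi_t$ in the form domain by $\psi_t\circ X_t=\psi\prod_iJ_i^{-1/2}$. Since $\psi\in H_0^1(W_N)$, we have $(\psi_t-\psi)/t\to-D\psi$ in $L^2$. The energy of $\psi_t$ is
$$e(t)=\int\Big[\frac12\sum_iJ_i^{-2}\Big(\partial_i\psi-\frac{t\phi''(x_i)}{2J_i}\psi\Big)^2+U_N(X_t(x))\,\psi^2\Big]dx.$$
This is smooth in $t$ and minimal at $t=0$. Moreover, $\mathfrak q(\psi_t-\psi)=\mathfrak q(\psi_t)=e(t)-e(0)$. Lower semicontinuity of $\mathfrak q$ gives $m_3\leq\frac12e''(0)$.

At $t=0$, the second derivative of the $i$-th kinetic term is at most $C(\phi'(x_i)^2(\partial_i\psi)^2+\phi''(x_i)^2\psi^2)$. The second derivative of $U_N\circ X_t$ is
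$$\omega^2\sum_i\phi(x_i)^2+2\sum_{i<j}w(x_j-x_i)\Big(\frac{\phi(x_j)-\phi(x_i)}{x_j-x_i}\Big)^2.$$
The kinetic and interaction energies of $\psi$ are each at most $E_N$, and the bound follows.
\end{proof}

\begin{theorem}\label{thrm:Coulomb}
Let $s=1$, $\gamma>0$, $\omega_N^2=\gamma N^{-2}\log N$ and $0<\delta<1/2$. There are $c,C>0$, depending on $\gamma$ and $\delta$, such that for all large $N$,
$$c\sqrt{\log N}\leq\max_{\delta N\leq j\leq(1-\delta)N}\Var x_j\leq C\sqrt{\log N}.$$
\end{theorem}
\begin{proof}
Let $I$ be the set of indices in the maximum, let $m=|I|$, and call the maximum $V$. By Lemma~\ref{lem:macroCoulomb}, $c\leq\E g_k\leq C$ for all $k\in I$ and large $N$. Lemma~\ref{lem:Fourier}, applied to coordinate vectors, gives
$$V\leq\frac1{m\omega_N}+C\sum_{p=1}^{m-1}\frac{1}{p\sqrt{\log(1+m/(2p))}}.$$
The terms with $2^{-k-1}m\leq p<2^{-k}m$ contribute at most $C/\sqrt{k+1}$. Summing over $k\leq\log_2m$ proves the upper bound.

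For the lower bound, fix $\delta<\delta'<1/2$ and a nonzero real smooth function $\chi$ with compact support in $(\alpha(\delta'),\alpha(1-\delta'))$. For $1/N\leq q\leq1$, apply Lemma~\ref{lem:sumRules} to $\chi(x/N)\cos qx$ and to $\chi(x/N)\sin qx$. Let $M_k$ be the moments of the sum of the two spectral measures. By Lemma~\ref{lem:macroCoulomb},
$$M_1=\frac12\E\sum_i\chi(x_i/N)^2\geq cN,\qquad M_3\leq Cq^2N\log N.$$
H\"older's inequality gives $M_0\geq M_1^{3/2}M_3^{-1/2}$. In terms of the counting function $\mathcal N(x)=\#\{i:x_i\leq x\}$, this reads
$$\E\Big|\int\chi(x/N)e^{\mathrm iqx}\big(\mathcal N(x)-\E\mathcal N(x)\big)dx\Big|^2\geq\frac{cN}{q\sqrt{\log N}}.$$
Integrate over $1/N\leq q\leq1$ and use Plancherel's theorem:
$$\int\chi(x/N)^2\Var\mathcal N(x)\,dx\geq cN\sqrt{\log N}.$$
Hence $\Var\mathcal N(x)\geq c\sqrt{\log N}$ for some $x$ with $x/N$ in the support of $\chi$.

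Choose $j$ with $\E x_j\leq x<\E x_{j+1}$. For large $N$ we have $\delta'N\leq j\leq(1-\delta')N$. Let $0\leq k\leq(\delta'-\delta)N/2$. If $|\mathcal N(x)-j|>k$, then $x_{j+k+1}\leq x$ or $x_{j-k}>x$. Since the mean gaps are bounded below, one of these two particles is then at distance at least $ck$ from its mean. By \eqref{eq:tails},
$$\mathbb P(|\mathcal N(x)-j|>k)\leq Ce^{-ck/\sqrt V}.$$
As $|\mathcal N(x)-j|\leq N$ always, we get
$$c\sqrt{\log N}\leq\E(\mathcal N(x)-j)^2\leq C(1+V)+CN^2e^{-cN/\sqrt V}.$$
The last term tends to zero by the upper bound on $V$, and the lower bound follows.
\end{proof}

\end{document}
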